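\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{quest}[theo]{Question}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\D{\mathbb D}
\def\H{\mathcal H}
\def\M{\mathcal M}
\def\eps{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\capa}{Cap}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Distortion of Riesz capacity and the Painlev\'e problem for quasiregular mappings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Tolsa's description of the removable sets for bounded analytic functions involves the Menger curvature of measures. We show that for $K$-quasiregular mappings with $K>1$ the curvature drops out: a compact planar set is removable if and only if all its $K$-quasiconformal images have zero Riesz capacity $\dot C_{2/3,3/2}$. As a consequence, bounded and continuous $K$-quasiregular mappings have the same removable sets. Both statements are false for $K=1$.

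For small $k=\frac{K-1}{K+1}$ we also find nonremovable subsets of the circle of dimension less than $1-\frac74k^2$. This gives a negative answer to a question of Astala, Clop, Mateu, Orobitg and Uriarte-Tuero.
\end{abstract}

\section{Introduction}

Let $K\geq1$ and $k=\frac{K-1}{K+1}$. A continuous mapping $f\in W^{1,2}_{loc}(\Omega)$ of an open set $\Omega\subset\C$ is {\it $K$-quasiregular} if
$$|\overline\partial f|\leq k\,|\partial f|\quad\text{a.e. in }\Omega,$$
and {\it $K$-quasiconformal} if it is also a homeomorphism. All quasiconformal mappings below are defined on the whole plane. A compact set $E$ is {\it removable for bounded $K$-quasiregular mappings}, or {\it $K$-removable}, if for each open $\Omega\supset E$ the bounded $K$-quasiregular mappings of $\Omega\setminus E$ extend $K$-quasiregularly to $\Omega$. It is {\it removable for continuous $K$-quasiregular mappings} if each continuous $f:\Omega\to\C$ that is $K$-quasiregular off $E$ is $K$-quasiregular in $\Omega$.

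For $K=1$ these sets are the null sets of the analytic capacity $\gamma$ and of the continuous analytic capacity $\alpha$, respectively. Their geometric description is due to David \cite{D} for $\gamma$ and sets of finite length, and to Tolsa \cite{T1}, \cite{T2} in general. Roughly, $\gamma(F)$ can be positive for two reasons: $F$ may be large, or it may be flat. Largeness is measured by
\begin{equation}\label{cap}
\capa(F)=\sup_\mu I(\mu)^{-1/2},\qquad I(\mu)=\iiint\frac{d\mu(x)\,d\mu(y)\,d\mu(z)}{\diam\{x,y,z\}^2},
\end{equation}
where $\mu$ ranges over the probability measures on $F$. By Wolff's inequality \cite[Section 4.5]{AH}, $\capa$ is comparable to the Riesz capacity $\dot C_{2/3,3/2}$. One has
\begin{equation}\label{chain}
c\,\capa(F)\leq\alpha(F)\leq\gamma(F),
\end{equation}
but a segment has $\gamma>0$ and $\alpha=\capa=0$.

For general $K$, Stoilow factorization shows that
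\begin{equation}\label{stoilow}
E\text{ is $K$-removable}\iff\gamma(\phi(E))=0\text{ for all $K$-quasiconformal }\phi,
\end{equation}
see \cite{ACMOU}, \cite{TU}. Astala \cite{A} identified $\frac2{K+1}$ as the critical dimension. Astala, Clop, Mateu, Orobitg and Uriarte-Tuero \cite{ACMOU} discovered that for $K>1$ sets of $\sigma$-finite $\H^{2/(K+1)}$-measure are $K$-removable. Tolsa and Uriarte-Tuero \cite{TU} then weakened this hypothesis to
\begin{equation}\label{tu}
\dot C_{\frac{2K}{2K+1},\frac{2K+1}{K+1}}(E)=0,
\end{equation}
with sharp indices. Both proofs exploit the fact that a rectifiable set cannot be compressed down to dimension $\frac2{K+1}$. They therefore do not apply to sets of larger dimension, many of which are removable \cite[Corollary 4.4]{ACMOU}.

Our main result gives a condition that is both necessary and sufficient, for arbitrary compact sets. It says that when $K>1$, flatness is never the reason for nonremovability.

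\begin{theo}\label{main}
Let $K>1$ and let $E\subset\C$ be compact. The following are equivalent.
\begin{itemize}
\item[(i)] $E$ is removable for bounded $K$-quasiregular mappings.
\item[(ii)] $E$ is removable for continuous $K$-quasiregular mappings.
\item[(iii)] $\dot C_{2/3,3/2}(\phi(E))=0$ for every $K$-quasiconformal $\phi$. That is, for every such $\phi$ and every probability measure $\mu$ on $E$,
$$\iiint\frac{d\mu(x)\,d\mu(y)\,d\mu(z)}{\diam\{\phi(x),\phi(y),\phi(z)\}^2}=\infty .$$
\end{itemize}
\end{theo}

For $K=1$ the segment satisfies (ii) and (iii) but not (i). Condition (iii) involves only the size of the images of $E$, so the Painlev\'e problem becomes a question on the distortion of distances. The condition does retain a quantifier over the mappings, and we do not obtain a criterion in terms of the Euclidean distances in $E$ alone.

Theorem \ref{main} comes from the following distortion estimate.

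\begin{theo}\label{quant}
For each $K>1$ there is $c(K)>0$ with the following property. If $E$ is a compact set with more than one point and $\phi$ is $K$-quasiconformal, then there is a $K$-quasiconformal mapping $\widetilde\phi$ such that
$$\frac{\capa(\widetilde\phi(E))}{\diam\widetilde\phi(E)}\geq c(K)\,\frac{\gamma(\phi(E))}{\diam\phi(E)}.$$
\end{theo}

The point is that the dilatation does not increase. If it is allowed to grow, a theorem of Bishop \cite{B} gives every compact set of positive dimension an image of dimension greater than one. Here, however, $\phi$ may have dilatation exactly $K$ almost everywhere, and then its Beltrami coefficient can be moved only into a half-plane of directions at each point. We shall see that two such half-planes, one on each side of a line, always leave enough freedom to stretch the line on average. The mapping $\widetilde\phi$ is obtained by doing this at infinitely many locations and scales.

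We also consider subsets of the circle. For small $k$, those of dimension less than $1-Ck^2$ are $K$-removable \cite[Corollary 4.4]{ACMOU}. Question 4.5 of \cite{ACMOU} asks whether one can take $C=1$, as Smirnov's bound $1+k^2$ for the dimension of quasicircles \cite{S} suggests. The answer is no.

\begin{theo}\label{circle}
For all sufficiently small $k>0$ there is a compact set $E\subset\partial\D$ with $\dim(E)<1-\frac74k^2$ that is not $K$-removable.
\end{theo}

Section 2 shows that a measure of finite curvature resembles a line at most of the relevant scales. In Section 3 we stretch these scales. Theorems \ref{main} and \ref{quant} are deduced in Section 4, and Section 5 contains the examples on the circle. The letters $c,C$ denote positive absolute constants, unless a dependence is indicated. Discs $B(x,r)$ are open.

\section{Flat scales}

Let $c(x,y,z)$ be the reciprocal of the radius of the circle through $x,y,z$, with value $0$ for collinear points. For a finite positive measure $\mu$ write
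$$c_\mu^2(x)=\iint c(x,y,z)^2\,d\mu(y)\,d\mu(z),\qquad
\Delta_\mu(x,r)=\frac{\mu(B(x,r))}r-\frac{\mu(B(x,2r))}{2r}.$$
We call $\mu$ {\it admissible} if $\mu(B(x,r))\leq r$ for all $x,r$ and $\int c_\mu^2\,d\mu\leq\|\mu\|$. We use three theorems of Tolsa.

\begin{theo}\label{tolsa}
Let $F\subset\C$ be compact.
\begin{itemize}
\item[(a)] {\rm\cite{T1}} $F$ supports an admissible measure with $\|\mu\|\geq c\,\gamma(F)$.
\item[(b)] {\rm\cite{T2}} If $F$ supports an admissible measure with $\mu(B(x,r))/r\to0$ as $r\to0$ for every $x$, then $\alpha(F)\geq c\,\|\mu\|$.
\item[(c)] {\rm\cite{T3}} Every admissible measure satisfies
$\int\!\int_0^\infty\Delta_\mu(x,r)^2\,\frac{dr}r\,d\mu(x)\leq C\,\|\mu\|$.
\end{itemize}
\end{theo}

In this section and the next, $F$ is a compact set with $0\in F$ and $\diam F=\frac12$, and $\mu\neq0$ is an admissible measure on $F$. For $x\in\supp\mu$ and $j\geq0$ put
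$$r_j=2^{-j},\qquad\theta_j(x)=\frac{\mu(B(x,r_j))}{r_j}\leq1 .$$
The pair $(x,j)$ is {\it doubling} if
\begin{equation}\label{doubling}
\mu(B(x,Rr_j))\leq3R^{11/10}\mu(B(x,r_j))\qquad\text{for all }R\geq1 .
\end{equation}

\begin{lem}\label{dominate}
For every $(x,j)$ there is a doubling pair $(x,l)$ with $l\leq j$ and $\theta_j(x)\leq2^{-(j-l)/10}\theta_l(x)$.
\end{lem}
\begin{proof}
Let $l$ maximize $2^{l/10}\theta_l(x)$ over $0\leq l\leq j$. Then $\mu(B(x,2^nr_l))\leq2^{11n/10}\mu(B(x,r_l))$ for $0\leq n\leq l$. The same holds for $n>l$, because $F\subset B(x,1)$. Since $2^{11/10}<3$, (\ref{doubling}) follows.
\end{proof}

Let $\M$ be the set of Radon measures $m$ with
$$m(B(0,1))\leq1\leq m(\overline B(0,1)),\qquad m(B(0,R))\leq3R^{11/10}\quad(R\geq1).$$
It is compact and metrizable in the vague topology, and we fix a metric on it. It contains $m_0=\frac12\H^1|_\R$. A doubling pair $(x,j)$ is {\it $\eta$-flat} if for some unimodular $v$ the measure
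\begin{equation}\label{blowup}
m(A)=\frac{\mu(x+r_jvA)}{\mu(B(x,r_j))}
\end{equation}
is at distance less than $\eta$ from $m_0$. For each $\eta$-flat pair we fix one such $v=v(x,j)$.

The next lemma is proved by compactness, in the spirit of \cite{CGLT}.

\begin{lem}\label{nonflat}
Let $N_j$ be the set of $x$ for which $(x,j)$ is doubling but not $\eta$-flat. Then
$$\sum_{j\geq0}\int_{N_j}\theta_j^2\,d\mu\leq C(\eta)\,\|\mu\| .$$
\end{lem}
\begin{proof}
For $m\in\M$ and $R>1$ let $A_R=\{1/R<|y|<R\}$ and
$$\mathcal E_R(m)=\iint_{A_R\times A_R}\sin^2\Big(\arg\frac yz\Big)dm(y)\,dm(z)+\int_{B(0,R)}\int_{1/R}^R\Delta_m(y,s)^2\,\frac{ds}s\,dm(y).$$
This is nondecreasing in $R$ and lower semicontinuous in $m$. For the second term, note that if $m_n\to m$ and $y_n\to y$, then $m_n(B(y_n,s))\to m(B(y,s))$ for all but countably many $s$. Thus the inner integrals converge locally uniformly in $y$, to a continuous function.

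Suppose that $\mathcal E_R(m)=0$ for all $R$. By the first term, $m$ is carried by a line $L$ through $0$. By the second term and left continuity in $s$, for $m$-a.e. $y$ the function $m(B(y,s))/s$ is invariant under $s\mapsto2s$. In particular it is bounded, so $m=u\,\H^1|_L$ for some density $u$. Letting $s\to0$ along $2^{-n}s$ gives
$$m(B(y,s))=2s\,u(y)\qquad\text{for $m$-a.e. $y$ and all }s>0.$$
Letting $s\to\infty$, we see that $u$ is $m$-a.e. equal to a constant. The same identity then shows that $u$ equals this constant a.e. on $L$. Hence $m$ is a rotation of $m_0$.

By compactness of $\M$ there is thus $R=R(\eta)$ such that $\mathcal E_R(m)\geq1/R$ whenever no rotation of $m$ is at distance less than $\eta$ from $m_0$. Apply this to (\ref{blowup}) with $v=1$, and recall that $c(0,y,z)=2|\sin\arg(y/z)|/|y-z|$. For $x\in N_j$ we obtain
$$\frac{\theta_j(x)^2}R\leq R^2\iint_{(x+r_jA_R)^2}c(x,y,z)^2\,d\mu\,d\mu+\frac1{\mu(B(x,r_j))}\int_{B(x,Rr_j)}\int_{r_j/R}^{Rr_j}\Delta_\mu(y,s)^2\frac{ds}s\,d\mu(y).$$
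A covering by discs of radius $r_j/2$ shows that $\int_{B(y,Rr_j)}\mu(B(x,r_j))^{-1}d\mu(x)\leq CR^2$. Now integrate in $x$, sum in $j$, and use admissibility and Theorem \ref{tolsa}(c).
\end{proof}

For an $\eta$-flat pair $(x,j)$ and $0<s\leq\frac12$ consider two discs, one on each side of the approximating line:
$$U^s(x,j)=B(x+ir_jv,\,sr_j)\cup B(x-ir_jv,\,sr_j).$$
Curvature controls their mass. Set
$$e_j(x)=\iint_{\{r_j/2<|y-x|,\,|z-x|<2r_j\}}c(x,y,z)^2\,d\mu(y)\,d\mu(z),$$
so that $\sum_j\int e_j\,d\mu\leq2\|\mu\|$.

\begin{lem}\label{leak}
If $\eta$ is small enough and $(x,j)$ is $\eta$-flat, then
$$\theta_j(x)^2\,\frac{\mu(U^{1/2}(x,j))}{\mu(B(x,r_j))}\leq C\,e_j(x).$$
\end{lem}
\begin{proof}
For small $\eta$ the disc $B'=B(x+r_jv,r_j/4)$ has $\mu(B')\geq\frac18\mu(B(x,r_j))$. If $y\in U^{1/2}(x,j)$ and $z\in B'$, the angle at $x$ lies between $45^\circ$ and $135^\circ$, so $c(x,y,z)\geq c/r_j$. Integrate over such $y$ and $z$.
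\end{proof}

\section{Distortion of flat measures}

We write $\nu_g=\overline\partial g/\partial g$ for the Beltrami coefficient. A quasiconformal mapping is {\it principal} if it is conformal near $\infty$ and has the form $z+O(1/z)$ there. Standard facts on these mappings can be found in \cite{AIM}. This section is devoted to the following result.

\begin{theo}\label{stretch}
Let $K>1$, let $\phi$ be $K$-quasiconformal, and let $F$ and $\mu$ be as in Section 2. There are a principal mapping $\Psi$, conformal outside $B(0,2)$, and a compact set $F'\subset F$ such that $\Psi\circ\phi$ is $K$-quasiconformal and
$$\mu(F')\geq\tfrac12\|\mu\|,\qquad I\big(\Psi_*(\mu|_{F'})\big)\leq C(K)\,\|\mu\| .$$
\end{theo}

We begin with a single scale. The first variation of $\int_\R\log|\psi'|$ vanishes under deformations supported off the line, a fact familiar from the study of quasicircles, cf.\ \cite{AIPP}. What we need is that the second variation can be made positive within the class of $K$-quasiconformal mappings. Put
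$$D^\pm=B(\pm i,\tfrac1{100}),\qquad V=B(i,\tfrac1{10})\cup B(-i,\tfrac1{10}).$$

\begin{lem}\label{bend}
There are absolute constants $t,c_0,\delta_0\in(0,1)$ with the following property. Let $f$ be $K$-quasiconformal and $0<\delta\leq\min\{\delta_0,k(1-k^2)/10\}$. Then there is a principal mapping $\psi$ such that
\begin{itemize}
\item[(a)] $|\nu_\psi|\leq\delta$, $\nu_\psi=0$ outside $D^+\cup D^-$, and $\psi\circ f$ is $K$-quasiconformal;
\item[(b)] for $\zeta,\zeta'\notin V$, with the quotient read as $\psi'(\zeta)$ if $\zeta=\zeta'$,
$$\left|\frac{\psi(\zeta)-\psi(\zeta')}{\zeta-\zeta'}-1\right|\leq\frac{C\delta}{(1+|\zeta|)(1+|\zeta'|)};$$
\item[(c)] $\displaystyle\int_\R\big(|\psi'(x)|^{-t}-1\big)\,dx\leq-c_0\,\delta^2$.
\end{itemize}
\end{lem}
\begin{proof}
Write $\nu_{f^{-1}}=\sigma=s\,\omega$, with measurable $0\leq s\leq k$ and $|\omega|=1$. If $\nu=\nu_\psi$, then $\psi\circ f$ is $K$-quasiconformal exactly when $|\nu-\sigma|\leq k|1-\overline\sigma\nu|$ a.e. Squaring, we see that it is enough to have
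\begin{equation}\label{allowed}
|\nu|^2-2(1-k^2)\,s\re(\nu\overline\omega)+s^2-k^2\leq0 .
\end{equation}
This holds where $\nu=0$. It also holds where $|\nu|=\delta$ and $\re(\nu\overline\omega)\geq\delta/10$. Indeed, the left side is then at most $\delta^2-\frac34k^2$ if $s\leq k/2$, and at most $\delta^2-k(1-k^2)\delta/10$ if $s\geq k/2$.

Choose sets $S^\pm\subset D^\pm$ of area at least $|D^\pm|/20$ on which $\arg\omega$ stays within $9^\circ$ of a constant. All unimodular numbers $u^\pm$ within $75^\circ$ of that constant satisfy $\re(u^\pm\overline\omega)\geq\cos84^\circ>\frac1{10}$ on $S^\pm$. The products $u^+u^-$ fill an arc of $300^\circ$, so we can pick $u^\pm$ with
\begin{equation}\label{phase}
|\arg(-u^+u^-)|\leq30^\circ .
\end{equation}
Let $\psi$ be the principal mapping with coefficient $\nu=\delta(u^+\chi_{S^+}+u^-\chi_{S^-})$. Then (\ref{allowed}) holds, and so does (a).

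The function $h=\overline\partial\psi$ vanishes outside $S^+\cup S^-$. The Neumann series for the Beltrami equation gives $\|h-\nu\|_2\leq C\delta^2$. Moreover,
$$\psi(\zeta)=\zeta+\frac1\pi\int\frac{h(z)}{\zeta-z}\,dA(z),\qquad p(\zeta):=\psi'(\zeta)-1=-\frac1\pi\int\frac{h(z)}{(\zeta-z)^2}\,dA(z)$$
for $\zeta\notin V$, which proves (b). By the residue theorem, $\int_\R p\,dx=0$ and
$$\int_\R p^2\,dx=\frac2{\pi^2}\int_{S^+}\!\int_{S^-}h(z)\,h(z')\,\frac{-4\pi i}{(z-z')^3}\,dA(z')\,dA(z).$$
Here $|z-z'-2i|\leq\frac1{50}$, so the kernel has modulus greater than $1$ and argument within $2^\circ$ of $0$. By (\ref{phase}), $\re\int_\R p^2\,dx\leq-c\delta^2+C\delta^3$. Since $\log|1+p|=\re p-\frac12\re p^2+O(|p|^3)$, for small $\delta_0$ we get
$$\int_\R\log|\psi'|\,dx\geq c\,\delta^2,\qquad\int_\R\log^2|\psi'|\,dx\leq C\delta^2 .$$
Finally $|\psi'|^{-t}-1\leq-t\log|\psi'|+t^2\log^2|\psi'|$ on $\R$, and (c) follows for small $t$.
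\end{proof}

We now fix the parameters. Let $\eps=\frac1{100}$. We take $\delta=\delta(K)$ as in Lemma \ref{bend}, and below a few further absolute constants that appear in Lemma \ref{influence}. By quasisymmetry \cite[Chapter 3]{AIM} we may also assume that every quasiconformal $g$ with $|\nu_g|\leq\delta$ satisfies
\begin{equation}\label{qs}
c\left(\frac{|x-y|}{|x-z|}\right)^{1+\eps}\leq\frac{|g(x)-g(y)|}{|g(x)-g(z)|}\leq C\left(\frac{|x-y|}{|x-z|}\right)^{1-\eps},\qquad0<|x-y|\leq|x-z| .
\end{equation}
If such a $g$ is conformal in $B(x,r/8)$ and in $B(y,r/8)$, then
\begin{equation}\label{slow}
|g'(x)|\leq C\,(1+|x-y|/r)^{2\eps}\,|g'(y)| .
\end{equation}
For $|x-y|\leq r/16$ this is Koebe's distortion theorem. Otherwise, by that theorem and (\ref{qs}), both derivatives agree with $|g(x)-g(y)|/|x-y|$ up to a factor $C(|x-y|/r)^\eps$.

Put $c_1=c_0\delta^2/4$. A large constant $\Lambda$ and a small constant $\eta$, both depending only on $K$, will be chosen in Lemma \ref{decrement}. From the start we require that Lemma \ref{leak} applies, that $\Lambda\geq100$, and that every univalent $g$ in $B(0,\Lambda)$ with $g(0)=0$, $g'(0)=1$ satisfies
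\begin{equation}\label{koebe}
|g(\zeta)-\zeta|\leq\tfrac1{100}\qquad\text{for }|\zeta|\leq2 .
\end{equation}

\medskip
\noindent{\bf The construction.} We select $\eta$-flat pairs $(x_n,j_n)$, with $j_n$ nondecreasing, and define principal mappings $\Psi_n$. Write
$$\rho_n=r_{j_n},\quad B_n=B(x_n,\rho_n),\quad U_n^s=U^s(x_n,j_n),\quad\Omega_n=\C\setminus\bigcup_{l\leq n}\overline{U_l^{1/4}} .$$
We start from $\Psi_0(z)=z$ and $\Omega_0=\C$, and we maintain the properties
\begin{equation}\label{maintain}
\Psi_n\circ\phi\text{ is $K$-quasiconformal},\qquad|\nu_{\Psi_n}|\leq\delta,\qquad\nu_{\Psi_n}=0\text{ outside }\bigcup_{l\leq n}U_l^{1/8}.
\end{equation}
On $\Omega_n$ define
$$X_n=|\Psi_n'|^{-t},\qquad Y_n=\max_{0\leq l\leq n}X_l\geq1,\qquad w_n=X_nY_n^{-1/2}.$$

The scales $j=0,1,2,\dots$ are treated in turn. Suppose we are at scale $j$ and $\Psi_{n-1}$ is the last mapping constructed. Call $x\in\supp\mu$ {\it eligible} if
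\begin{itemize}
\item[(E1)] $(x,j)$ is doubling and $\eta$-flat,
\item[(E2)] $B(x,\Lambda r_j)\subset\Omega_{n-1}$,
\item[(E3)] $\mu(U^{1/2}(x,j))\leq\frac18c_1\,w_{n-1}(x)\,\mu(B(x,r_j))$.
\end{itemize}
If no point is eligible, set $n(j)=n-1$ and pass to scale $j+1$. Otherwise let $x_n$ be an eligible point, $j_n=j$, $v_n=v(x_n,j)$, and
$$T_n(z)=\frac{z-\Psi_{n-1}(x_n)}{\rho_nv_n\Psi_{n-1}'(x_n)},\qquad g_n(\zeta)=T_n\circ\Psi_{n-1}(x_n+\rho_nv_n\zeta).$$
Let $\psi_n$ be given by Lemma \ref{bend} for $f=T_n\circ\Psi_{n-1}\circ\phi$. Define
$$\Psi_n=T_n^{-1}\circ\psi_n\circ T_n\circ\Psi_{n-1},$$
and look again for an eligible point at scale $j$.

By (E2), $g_n$ is univalent in $B(0,\Lambda)$, so (\ref{koebe}) gives
\begin{equation}\label{inside}
g_n^{-1}(V)\subset B(i,\tfrac18)\cup B(-i,\tfrac18).
\end{equation}
Thus the new dilatation is supported in $U_n^{1/8}$, where $\Psi_{n-1}$ is conformal, and (\ref{maintain}) is preserved. Condition (E2) also shows that the discs $B_n$ of a given scale are disjoint. Each scale is therefore completed in finitely many steps.

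The coefficients $\nu_{\Psi_n}$ converge a.e. and vanish outside a fixed compact subset of $B(0,2)$. Hence $\Psi_n$ converges locally uniformly to a principal mapping $\Psi$, and $\Psi\circ\phi$ is $K$-quasiconformal. If there are only finitely many steps, $\Psi$ is the last mapping.

The doubling condition limits the combined effect of the steps of one scale.

\begin{lem}\label{influence}
(a) If $x\in\Omega_n$ and the steps $n'+1,\dots,n$ belong to at most $l$ different scales, then
$$2^{-l/20}\leq|\Psi_n'(x)|/|\Psi_{n'}'(x)|\leq2^{l/20}.$$
(b) If $x,y\in\bigcap_n\Omega_n$ and $|x-y|\geq r_j$, then $|\Psi(x)-\Psi(y)|\geq c\,r_j\,|\Psi_{n(j)}'(x)|$.
\end{lem}
\begin{proof}
Let $b_n(x)=(1+|x-x_n|/\rho_n)^{-1+\eps}$. By (\ref{qs}) and (\ref{koebe}),
\begin{equation}\label{growth}
1+|g_n(\zeta)|\geq c\,(1+|\zeta|)^{1-\eps}.
\end{equation}
Together with (\ref{inside}) and Lemma \ref{bend}(b), this gives, for small $\delta$,
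\begin{equation}\label{onestep}
\left|\log\frac{|\Psi_n(x)-\Psi_n(y)|}{|\Psi_{n-1}(x)-\Psi_{n-1}(y)|}\right|\leq C\delta\,b_n(x)\,b_n(y),\qquad x,y\in\Omega_n .
\end{equation}
For $x=y$ the quotient is that of the derivatives.

Suppose that $N$ of the points $x_n$ of scale $j$ lie in a disc of radius $Rr_j$, $R\geq1$. The discs $B_n$ are disjoint. Applying (\ref{doubling}) to the one of least measure, we get $N\leq3(2R+1)^{11/10}$. Since $\frac32(1-\eps)>\frac{11}{10}$, it follows that
\begin{equation}\label{count}
\sum_{n:\,j_n=j}b_n(x)^{3/2}\leq C\qquad\text{for all $x\in\C$ and all }j.
\end{equation}
The constants in (\ref{onestep}) and (\ref{count}) do not depend on $\Lambda$ or $\eta$. So (a) holds once $\delta$ is below an absolute constant.

For (b), note that $\Psi_{n(j)}$ is conformal in $B(x,r_j/8)$. Koebe's one-quarter theorem gives
$$|\Psi_{n(j)}(x)-\Psi_{n(j)}(y)|\geq\tfrac1{32}\,r_j\,|\Psi_{n(j)}'(x)| .$$
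If $j_n=l>j$, one of $x,y$ is at distance at least $r_j/2$ from $x_n$. Therefore
$$b_n(x)\,b_n(y)\leq C\,2^{-(l-j)/3}\big(b_n(x)^{3/2}+b_n(y)^{3/2}\big).$$
By (\ref{count}), the right sides of (\ref{onestep}) with $n>n(j)$ have a bounded sum, and (b) follows.
\end{proof}

Each step stretches $\mu$ on average, but it compresses some points. We must prevent these compressions from accumulating. Borrowing Burkholder's device for maximal inequalities \cite{Bu}, we consider
$$\Phi_n=\int_{\Omega_n}\big(Y_n^{1/2}+X_nY_n^{-1/2}\big)\,d\mu,\qquad\Phi_0=2\|\mu\| .$$
Note that if $y\in\Omega_{n-1}$, then all $\Psi_l$ with $l<n$ are conformal in $B(y,\rho_n/8)$. So (\ref{slow}) applies to each of them, and
\begin{equation}\label{weight}
w_{n-1}(y)\leq C\,(1+|y-x_n|/\rho_n)^{3\eps}\,w_{n-1}(x_n),\qquad y\in\Omega_{n-1}.
\end{equation}

\begin{lem}\label{decrement}
If $\Lambda$ is large and $\eta$ is small, depending only on $\delta$, then at every step
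$$\Phi_n\leq\Phi_{n-1}-c_1\,w_{n-1}(x_n)\,\mu(B_n).$$
\end{lem}
\begin{proof}
On $\Omega_n$ we have
$$Y_n^{1/2}+X_nY_n^{-1/2}\leq Y_{n-1}^{1/2}+X_nY_{n-1}^{-1/2}.$$
This is an equality if $X_n\leq Y_{n-1}$. Otherwise the left side is $2X_n^{1/2}$, and we use the inequality between the arithmetic and geometric means. Hence
$$\Phi_n-\Phi_{n-1}\leq\int_{\Omega_n}w_{n-1}\Big(\frac{X_n}{X_{n-1}}-1\Big)d\mu .$$
Substitute $y=x_n+\rho_nv_n\zeta$. Let $\widetilde\Omega$ correspond to $\Omega_n$, let $m$ be the measure (\ref{blowup}) of the pair $(x_n,j_n)$, and put
$$\widetilde w(\zeta)=\frac{w_{n-1}(y)}{w_{n-1}(x_n)},\qquad q=|\psi_n'|^{-t}-1 .$$
We have to prove that
\begin{equation}\label{goal}
\int_{\widetilde\Omega}\widetilde w\cdot(q\circ g_n)\,dm\leq-c_1 ,
\end{equation}
and we know from Lemma \ref{bend}(c) that $\int q\,dm_0\leq-2c_1$.

By Lemma \ref{bend}(b), (\ref{growth}) and (\ref{weight}), both integrands are bounded in modulus by $C(1+|\zeta|)^{-3/2}$. Since $m,m_0\in\M$, there is $R=R(\delta)$ such that the region $|\zeta|\geq R$ contributes at most $c_1/10$ to the integral of this bound against either measure. Fix a continuous function $0\leq\varphi\leq1$, equal to $1$ on $[-R,R]$ and supported in $\{|\zeta|<2R,\ |\im\zeta|<\frac12\}$. For $\Lambda>2R$ its support lies in $\widetilde\Omega$.

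All $\Psi_l$ with $l<n$ are univalent in $B(x_n,\Lambda\rho_n)$. By Koebe's theorem, $\widetilde w\to1$ and $g_n(\zeta)\to\zeta$ uniformly on $\supp\varphi$ as $\Lambda\to\infty$. The functions $q$ are uniformly bounded and uniformly Lipschitz in $|\im\zeta|\leq\frac34$. Thus $\widetilde w\cdot(q\circ g_n)-q\to0$ uniformly on $\supp\varphi$. Finally, as $\eta\to0$,
$$\int_{\overline B(0,R)}(1-\varphi)\,dm\to0,\qquad\int\varphi\,q\,dm-\int\varphi\,q\,dm_0\to0,$$
the latter by equicontinuity. These limits are uniform in $n$, $\mu$ and $\phi$. For suitable $\Lambda$ and $\eta$ the integral in (\ref{goal}) therefore differs from $\int q\,dm_0$ by at most $c_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stretch}]
{\bf Step 1. The set $F'$.} By Lemma \ref{decrement},
\begin{equation}\label{budget}
\Phi_n\leq2\|\mu\|,\qquad\sum_nw_{n-1}(x_n)\,\mu(B_n)\leq\frac2{c_1}\|\mu\| .
\end{equation}
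With (E3) this gives $\sum_n\mu(U_n^{1/2})\leq\frac14\|\mu\|$. The compact set $G=\supp\mu\setminus\bigcup_nU_n^{1/2}$ lies in every $\Omega_n$, and $\int_G\sup_nY_n^{1/2}\,d\mu\leq2\|\mu\|$ by monotone convergence. Hence the compact set
$$F'=\{x\in G:\ Y_n(x)\leq64\text{ for all }n\}$$
has $\mu(F')\geq\frac12\|\mu\|$. For $x\in F'$ write $a_j(x)=|\Psi_{n(j)}'(x)|$. Since $a_j^{-2}=X_{n(j)}^{2/t}$ and $X_n\leq Y_n\leq64$,
\begin{equation}\label{aw}
a_j^{-2}\leq C\,w_{n(j)}\leq C\qquad\text{on }F'.
\end{equation}

{\bf Step 2. The sum of the new densities.} We claim that
\begin{equation}\label{wolff}
\sum_{j\geq0}\int_{F'}\theta_j^2\,a_j^{-2}\,d\mu\leq C(K)\,\|\mu\| .
\end{equation}
By Lemmas \ref{dominate} and \ref{influence}(a), for each $x\in F'$ and $j\geq0$ there is a doubling pair $(x,l)$, $l\leq j$, with
$$\theta_j(x)/a_j(x)\leq2^{-(j-l)/20}\,\theta_l(x)/a_l(x).$$
So it is enough to sum over doubling pairs. Let $(x,j)$ be one, with $x\in F'$. The point $x$ was not eligible when scale $j$ was completed, and there are three cases.

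If (E1) fails, then $x\in N_j$. By (\ref{aw}) and Lemma \ref{nonflat}, these pairs contribute at most $C(K)\|\mu\|$.

If (E1) and (E2) hold, then (E3) fails with the weight $w_{n(j)}$. By (\ref{aw}) and Lemma \ref{leak},
$$\theta_j(x)^2a_j(x)^{-2}\leq C(K)\,\theta_j(x)^2\,\frac{\mu(U^{1/2}(x,j))}{\mu(B(x,r_j))}\leq C(K)\,e_j(x),$$
and these pairs also contribute at most $C(K)\|\mu\|$.

If (E2) fails, then $B(x,\Lambda r_j)$ meets the closure of $U_n^{1/4}$ for some $n\leq n(j)$. As $x\notin U_n^{1/2}$, we have
$$r_j\leq\rho_n\leq4\Lambda r_j,\qquad|x-x_n|<(\Lambda+2)\rho_n .$$
Lemma \ref{influence}(a), the monotonicity of $Y_n$ and (\ref{weight}) give
$$w_{n(j)}(x)\leq C(K)\,w_{n-1}(x)\leq C(K)\,w_{n-1}(x_n).$$
Each $n$ arises for at most $C(K)$ values of $j$, and $\theta_j\leq1$. These pairs therefore contribute at most
$$C(K)\sum_nw_{n-1}(x_n)\,\mu\big(B(x_n,(\Lambda+2)\rho_n)\big)\leq C(K)\,\|\mu\|,$$
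by (\ref{doubling}) and (\ref{budget}). This proves (\ref{wolff}).

{\bf Step 3. The energy.} By symmetry it suffices to integrate over the triples in $F'$ with $|x-z|\leq|x-y|$. The diagonal $x=y$ is a null set. If $r_j\leq|x-y|<r_{j-1}$, $j\geq1$, then Lemma \ref{influence} gives
$$\diam\{\Psi(x),\Psi(y),\Psi(z)\}\geq c\,r_{j-1}\,a_{j-1}(x),$$
and $y,z\in B(x,r_{j-1})$. Consequently
$$I\big(\Psi_*(\mu|_{F'})\big)\leq C\sum_{j\geq0}\int_{F'}\theta_j^2\,a_j^{-2}\,d\mu\leq C(K)\,\|\mu\| .\qedhere$$
\end{proof}

\section{Painlev\'e theorems}

\begin{proof}[Proof of Theorem \ref{quant}]
Composing $\phi$ with a similarity, we may assume that $F=\phi(E)$ contains $0$ and has diameter $\frac12$. We may also assume that $\gamma(F)>0$. Take $\mu$ from Theorem \ref{tolsa}(a), take $\Psi$ and $F'$ from Theorem \ref{stretch}, and set $\widetilde\phi=\Psi\circ\phi$. Since $I$ is homogeneous of degree $3$ in the measure,
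$$\capa(\widetilde\phi(E))\geq\left(\frac{\mu(F')^3}{C(K)\|\mu\|}\right)^{1/2}\geq c(K)\,\gamma(F).$$
A principal mapping that is conformal outside $B(0,2)$ sends this disc into $\overline B(0,4)$. Thus $\diam\widetilde\phi(E)\leq8$.
\end{proof}

For completeness we recall why the first inequality in (\ref{chain}) holds. Let $\mu$ be a probability measure on $F$ with $I=I(\mu)<\infty$. The potential
$$W(x)=\int_0^\infty\Big(\frac{\mu(B(x,r))}r\Big)^2\frac{dr}r$$
is lower semicontinuous, and $\int W\,d\mu\leq2I$. So $F_0=\{x\in F:W(x)\leq4I\}$ is compact and $\mu(F_0)\geq\frac12$. Since $c(x,y,z)\leq2/\diam\{x,y,z\}$, a small absolute multiple of $I^{-1/2}\mu|_{F_0}$ is admissible. Its linear density vanishes everywhere, because $W$ is finite on $F_0$. Theorem \ref{tolsa}(b) gives $\alpha(F)\geq cI^{-1/2}$.

\begin{proof}[Proof of Theorem \ref{main}]
Assume (i), and let $f$ be continuous in $\Omega\supset E$ and $K$-quasiregular off $E$. Then $f$ is bounded near $E$, so its restriction to $\Omega\setminus E$ has a $K$-quasiregular extension. As $\gamma(E)=0$, the set $E$ has no interior, and the extension is $f$ itself. This proves (ii).

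If (iii) fails, then by (\ref{chain}) there are a $K$-quasiconformal $\phi$ and a nonconstant bounded continuous function $h$ on $\C$ that is analytic off $\phi(E)$. The mapping $h\circ\phi$ is continuous and $K$-quasiregular off $E$. By Liouville's theorem it is not quasiregular in $\C$, so (ii) fails.

Finally, (iii) and Theorem \ref{quant} give $\gamma(\phi(E))=0$ for all $K$-quasiconformal $\phi$. By (\ref{stoilow}) this is (i).
\end{proof}

Theorem \ref{quant} and (\ref{chain}) also show that the three capacities become equivalent after maximizing over the mappings.

\begin{coro}
Let $K>1$ and let $E$ be a compact set with more than one point. Then
$$\sup_\phi\frac{\gamma(\phi(E))}{\diam\phi(E)}\simeq\sup_\phi\frac{\alpha(\phi(E))}{\diam\phi(E)}\simeq\sup_\phi\frac{\dot C_{2/3,3/2}(\phi(E))}{\diam\phi(E)},$$
where $\phi$ ranges over the $K$-quasiconformal mappings and the constants depend only on $K$.
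\end{coro}

Sets of $\sigma$-finite length have zero capacity $\dot C_{2/3,3/2}$ \cite[Theorem 5.1.9]{AH}. We therefore obtain the following, with no restriction on the dimension of $E$.

\begin{coro}\label{sigma}
Let $K>1$. If every $K$-quasiconformal image of a compact set $E$ has $\sigma$-finite length, then $E$ is $K$-removable.
\end{coro}

The earlier removability theorems now follow from distortion estimates for size alone. If $\H^{2/(K+1)}$ is $\sigma$-finite on $E$, the hypothesis of Corollary \ref{sigma} holds by \cite[Theorem 2.5]{ACMOU}. If $E$ satisfies (\ref{tu}), condition (iii) holds by \cite[Theorem 1.2(a)]{TU} with $p=\frac32$. Further distortion estimates for Riesz capacities are given in \cite{ACTUV}.

\section{Examples on the circle}

To prove Theorem \ref{circle} we use the lacunary Beltrami coefficient of Astala, Ivrii, Per\"al\"a and Prause \cite{AIPP}, placed on both sides of the line. Real multiples of it compress a set of positive length inside $\R$, and imaginary multiples expand that set. The idea is to leave the compressed set along the diagonal direction.

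Let $d=20$ and $a=\frac{\log d}{d-1}$. For $z=x+iy$ put
$$\nu(z)=e^{-id^jx}\qquad\text{if }ad^{-j}<y\leq ad^{1-j},\quad j=0,1,2,\dots$$
Set $\nu(z)=0$ for $y>ad$, and $\nu(\overline z)=\overline{\nu(z)}$. Then $\nu$ is $2\pi$-periodic, and $\nu(dz)=\nu(z)$ for $|y|<a$. For $\lambda\in\D$ let $f_\lambda$ be the quasiconformal mapping with coefficient $\lambda\nu$ that fixes $0$ and $2\pi$. It satisfies $f_\lambda(z+2\pi)=f_\lambda(z)+2\pi$, and it preserves $\R$ when $\lambda$ is real. Write
$$b=2(e^{-a}-e^{-ad}),\qquad\kappa=\frac{b^2}{\log d}=0.879\ldots>\frac78 .$$

\begin{lem}\label{exponent}
For each $\lambda\in\D$ there is a number $\beta(\lambda)$ such that
\begin{equation}\label{local}
\lim_{r\to0}\frac{\log\diam f_\lambda(B(x,r))}{\log r}=\beta(\lambda)\qquad\text{for a.e. }x\in\R .
\end{equation}
Moreover, $\beta(\lambda)=1+\kappa\re\lambda^2+O(|\lambda|^3)$ as $\lambda\to0$.
\end{lem}
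\begin{proof}
Write $f=f_\lambda$, and let $\langle\cdot\rangle$ denote the average over $[0,2\pi]$. The homeomorphism $P$ defined by $P(f(z))=f(dz)$ is conformal in $f(\{|y|<a\})$. Its iterate $P^n$ maps $f(B(x,ad^{1-n}))$ conformally onto $f(B(d^nx,ad))$. By Koebe's theorem and quasisymmetry,
$$\diam f(B(x,ad^{1-n}))\simeq|(P^n)'(f(x))|^{-1}=\prod_{j<n}|P'(f(d^jx))|^{-1},$$
with constants depending only on $\lambda$. The ergodic theorem for $x\mapsto dx$ modulo $2\pi$ gives (\ref{local}) with
$$\beta(\lambda)=1+\frac{h(\lambda)}{\log d},\qquad h(\lambda)=\Big\langle\log\frac{|P'\circ f|}d\Big\rangle .$$

To compute $h$, let $f_n$ be the mapping, normalized in the same way, whose coefficient is $\lambda\nu$ for $|y|>ad^{1-n}$ and $0$ otherwise. Define $P_n$ by $P_n(f_{n+1}(z))=f_n(dz)$. It is conformal in $f_{n+1}(\{|y|<a\})$, and by the chain rule
$$h_n(\lambda):=\Big\langle\log\frac{|P_n'\circ f_{n+1}|}d\Big\rangle=\langle\log|f_n'|\rangle-\langle\log|f_{n+1}'|\rangle .$$
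The mappings $f_n$ depend holomorphically on $\lambda$, so $h_n$ is harmonic. By compactness of normalized quasiconformal mappings, the $h_n$ are uniformly bounded for $|\lambda|\leq\frac12$. They converge to $h$, because $f_n\to f$ and $P_n\to P$ locally uniformly.

The derivative $\partial f_n/\partial\lambda$ at $\lambda=0$ is periodic and of polynomial growth, and its $\overline\partial$-derivative is the truncation of $\nu$. This determines it up to a constant. For $\xi=d^j$, a bounded solution of $\overline\partial u=e^{-i\xi x}\chi_{(a/\xi,\,ad/\xi]}(y)$ is
$$u=2i\,e^{-i\xi x}\int_y^\infty e^{\xi(y-s)}\chi_{(a/\xi,\,ad/\xi]}(s)\,ds,$$
and $\partial_xu=b\,e^{-i\xi x}$ on $\R$. The reflected strip contributes the complex conjugate. Hence, for fixed $n$,
$$f_n'(x)=1+2b\lambda\sum_{j=0}^{n-1}\cos(d^jx)+O(|\lambda|^2).$$
As $\langle f_n'\rangle=1$, this yields $\langle\log|f_n'|\rangle=-nb^2\re\lambda^2+O(|\lambda|^3)$. So every $h_n$ has second order Taylor polynomial $b^2\re\lambda^2$, and the same is true of the limit $h$.
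\end{proof}

\begin{proof}[Proof of Theorem \ref{circle}]
Since $2\kappa>\frac74$, we can fix $0<s<\sqrt2$ with $\kappa s^2>\frac74$, and then $s/\sqrt2<s'<1$. Put
$$\lambda_0=sk,\qquad\lambda_1=\lambda_0-s'k\,e^{i\pi/4}.$$
Then $\re\lambda_1^2=s(s-\sqrt2s')k^2<0$. For small $k$, Lemma \ref{exponent} gives
$$1/\beta(\lambda_0)<1-\tfrac74k^2,\qquad1/\beta(\lambda_1)>1 .$$
Choose a compact set $A\subset\R$ of positive length at every point of which (\ref{local}) holds for both parameters. For $\lambda=\lambda_0,\lambda_1$, quasisymmetry shows that the image under $f_\lambda$ of length on $\R$ has local dimension $1/\beta(\lambda)$ at every point of $f_\lambda(A)$. Thus $\dim f_\lambda(A)=1/\beta(\lambda)$.

The set $E=f_{\lambda_0}(A)$ lies in $\R$ and has dimension less than $1-\frac74k^2$. The mapping $\phi=f_{\lambda_1}\circ f_{\lambda_0}^{-1}$ satisfies
$$|\nu_\phi|\leq\frac{s'k}{|1-\lambda_0\lambda_1|}\leq k$$
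for small $k$, so it is $K$-quasiconformal. Since $\dim\phi(E)>1$, we have $\gamma(\phi(E))>0$, and $E$ is not $K$-removable. A M\"obius transformation carries $E$ into $\partial\D$ and preserves both dimension and removability.
\end{proof}

The number $\kappa$ is the lower bound found in \cite{AIPP} for the maximal asymptotic variance $\Sigma^2$ of the Beurling transform. The factor $2$ in the proof above suggests a replacement for \cite[Question 4.5]{ACMOU}.

\begin{quest}
As $k\to0$, is the infimum of the dimensions of the non-$K$-removable subsets of $\partial\D$ equal to $1-2\Sigma^2k^2+o(k^2)$?
\end{quest}

\begin{thebibliography}{ACMOU}

\bibitem[AH]{AH} D. R. Adams and L. I. Hedberg, {\it Function Spaces and Potential Theory}, Springer, 1996.

\bibitem[A]{A} K. Astala, Area distortion of quasiconformal mappings, {\it Acta Math.} 173 (1994), 37--60.

\bibitem[ACMOU]{ACMOU} K. Astala, A. Clop, J. Mateu, J. Orobitg and I. Uriarte-Tuero, Distortion of Hausdorff measures and improved Painlev\'e removability for quasiregular mappings, {\it Duke Math. J.} 141 (2008), 539--571. Numbering as in arXiv:math/0609327.

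\bibitem[ACTUV]{ACTUV} K. Astala, A. Clop, X. Tolsa, I. Uriarte-Tuero and J. Verdera, Quasiconformal distortion of Riesz capacities and Hausdorff measures in the plane, {\it Amer. J. Math.} 135 (2013), 17--52.

\bibitem[AIPP]{AIPP} K. Astala, O. Ivrii, A. Per\"al\"a and I. Prause, Asymptotic variance of the Beurling transform, {\it Geom. Funct. Anal.} 25 (2015), 1647--1687.

\bibitem[AIM]{AIM} K. Astala, T. Iwaniec and G. Martin, {\it Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

\bibitem[B]{B} C. J. Bishop, Quasiconformal mappings which increase dimension, {\it Ann. Acad. Sci. Fenn. Math.} 24 (1999), 397--407.

\bibitem[Bu]{Bu} D. L. Burkholder, Explorations in martingale theory and its applications, Lecture Notes in Math. 1464, Springer, 1991, 1--66.

\bibitem[CGLT]{CGLT} V. Chousionis, J. Garnett, T. Le and X. Tolsa, Square functions and uniform rectifiability, {\it Trans. Amer. Math. Soc.} 368 (2016), 6063--6102.

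\bibitem[D]{D} G. David, Unrectifiable $1$-sets have vanishing analytic capacity, {\it Rev. Mat. Iberoamericana} 14 (1998), 369--479.

\bibitem[S]{S} S. Smirnov, Dimension of quasicircles, {\it Acta Math.} 205 (2010), 189--197.

\bibitem[T1]{T1} X. Tolsa, Painlev\'e's problem and the semiadditivity of analytic capacity, {\it Acta Math.} 190 (2003), 105--149.

\bibitem[T2]{T2} X. Tolsa, The semiadditivity of continuous analytic capacity and the inner boundary conjecture, {\it Amer. J. Math.} 126 (2004), 523--567.

\bibitem[T3]{T3} X. Tolsa, Rectifiable measures, square functions involving densities, and the Cauchy transform, {\it Mem. Amer. Math. Soc.} 245 (2017), no. 1158.

\bibitem[TU]{TU} X. Tolsa and I. Uriarte-Tuero, Quasiconformal maps, analytic capacity, and non linear potentials, {\it Duke Math. J.} 162 (2013), 1503--1566. Numbering as in arXiv:0907.4188.

\end{thebibliography}

\end{document}
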